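# The two lowest Grzegorczyk classes have the same relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathcal E^0_*=\mathcal E^1_*$. This settles the first of the two inclusions $\mathcal E^0_*\subseteq\mathcal E^1_*\subseteq\mathcal E^2_*$, whose status has been open since Grzegorczyk's 1953 paper. The main tool is an extension of Barrington's theorem to all widths: an oblivious branching program can be made reversible, and its width divided by any constant (down to width 5), at polynomial cost in length. We also show that $\mathcal E^0_*$ contains every relation decidable with $n+O(\sqrt n)$ bits of work space.

## 1. Introduction

A function $f$ is defined by *bounded recursion* from $g,h,b$ if
$$f(0,\bar z)=g(\bar z),\qquad f(t+1,\bar z)=h(f(t,\bar z),t,\bar z),\qquad f(t,\bar z)\le b(t,\bar z).$$
The class $\mathcal E^0$ is the closure of zero, successor and the projections under composition and bounded recursion [Grz53]. Adding $x+y$ to the initial functions gives $\mathcal E^1$, and adding multiplication as well gives $\mathcal E^2$. We write $\mathcal E^n_*$ for the class of relations whose characteristic functions lie in $\mathcal E^n$.

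The function classes differ because their growth rates differ. Growth says nothing about relations, and it is a classical problem whether the inclusions
$$\mathcal E^0_*\subseteq\mathcal E^1_*\subseteq\mathcal E^2_*$$
are strict. See [Clo99], [DJMM, Open Question 17] and [Vol16].

Bournez, Durand and Ouazzani [BDO18] read bounded recursion as a discrete differential equation with an a priori bound on its solution, and so characterize the levels $n\ge3$ of the hierarchy. In their language, the first inclusion asks whether scalar equations with solutions in $[0,cx]$ decide more than those with solutions in $[0,x+c]$. The difficulty is that $\mathcal E^0$ has no pairing function, so it has no evident place to keep even one extra bit of state.

**Previous results.** Ritchie [Rit63] proved that $\mathcal E^2_*$ is deterministic linear space. The strongest earlier collapse results we know are Bel'tyukov's ([Bel79]; see [Clo99]). He showed that adding $x+\lceil x^{1-1/s}\rceil$ to $\mathcal E^0$, for fixed $s$, yields no new relations. He also showed that $\mathcal E^1_*=\mathcal E^2_*$ would imply $\mathcal E^0_*=\mathcal E^2_*$.

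**New results.**

**Theorem 1.** $\mathcal E^0_*=\mathcal E^1_*$. Moreover, a function $f\in\mathcal E^1$ belongs to $\mathcal E^0$ if and only if there are $i,c$ such that $f(\bar x)\le x_i+c$ for all $\bar x$.

The combinatorial core concerns oblivious branching programs. Such a program, of width $w$ and length $T$, has $w$ states, a start state, a set of accepting states, and $T$ instructions. Each instruction reads one input variable and applies to the state a map determined by its value. It is a *permutation program* if all these maps are bijections.

**Theorem 2.** Let $k\ge2$ and $m\ge1$. Every oblivious branching program of width $km$ and length $T$ is equivalent to a permutation program of width $5m$ and length $(kmT)^{O(\log k)}$. The implied constant is absolute.

The case $m=1$ follows from Barrington's theorem [Bar89]. The point is that the exponent does not depend on $m$. Taking $k=10$ shows that for every $w\ge5$, reversibility costs no width and only polynomial length.

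Our last result goes part of the way toward linear space.

**Theorem 3.** Suppose a relation is decided by a deterministic Turing machine with read-only input and one work tape over a two-letter alphabet. Suppose it uses at most $n+O(\sqrt n)$ work cells, where $n$ is the binary length of the largest argument. Then the relation is in $\mathcal E^0_*$.

We do not settle whether $\mathcal E^1_*=\mathcal E^2_*$.

**Method and credits.** Write a state as $(u,x)$ with $u<k$ and $x<m$. We store only $x$ and one of five tags. The time variable runs through guesses for $u$, and commutators undo the wrong guesses (Section 2). This works only for injective maps. The main step, in Section 3, therefore expresses a composition of arbitrary maps as a logarithmic-depth term in partial injections, with only a constant-factor increase in the number of states.

The commutator technique comes from Barrington [Bar89] and Ben-Or and Cleve [BC92]. The use of a clock in place of memory appears in Cai and Furst [CF91]. Guessing only the block of an intermediate state, and the landmarks of Section 5, follow Barnes, Buss, Ruzzo and Schieber [BBRS98]; see also Edenhofer [Ede26]. Those algorithms store a vector indexed by a block, whereas we store a single element of it. Reversibility by depth-first traversal comes from Sipser [Sip80] and Lange, McKenzie and Tapp [LMT00]. Applied directly, it would put the layer number into the state and multiply the width by $T$.

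## 2. Partial injections on five sheets

Write $[n]=\{0,\dots,n-1\}$. Logarithms are to base 2. Maps on finite sets act on the right and compose from left to right. We identify a partial injection with its set of pairs, also called *edges*.

Let $0$ be the empty map, $1$ the identity, and $1_U$ the identity on a subset $U$. We use four operations on the partial injections of a finite set:

- the product $AB$;
- the inverse $A^{-1}$;
- the test $\neg A$, which is the identity on the complement of $\operatorname{dom}A$;
- the union $A\sqcup B$, allowed only if $A$ and $B$ have disjoint domains and disjoint ranges.

A *term* is a formula built from atoms by these operations. Atoms have depth 0. Given values for its atoms, a term is *legal* if all its unions are allowed.

For a partial injection $A$ of $[K]\times[m]$ and $u,v\in[K]$, define the *block*
$$A^{uv}=\{(x,y):(u,x)A=(v,y)\}.$$
It is a partial injection of $[m]$.

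Take five copies of $[m]$, called *sheets*, and write $x_i$ for the copy of $x$ in sheet $i\in\{1,\dots,5\}$. For a partial injection $A$ of $[m]$ and distinct sheets $i,j,l$, put
$$A_{ijl}=\prod_{(x,y)\in A}(x_i\ \ y_j\ \ y_l).$$
This is a product of disjoint 3-cycles on $5m$ points. Its inverse is $A_{ilj}$.

**Lemma 4.** Let $K\ge2$, let $E$ be a term of depth $d$, and let $u,v\in[K]$. There is a word of length $K^{O(d)}$ whose letters have the form $0_{ijl}$, $1_{ijl}$, or $(A^{u'v'})_{ijl}$ with $A$ an atom of $E$, such that the following holds. Whenever the atoms are interpreted on $[K]\times[m]$ so that $E$ is legal, the product of the word is $(E^{uv})_{123}$.

*Proof.* First expand into blocks:
$$
\begin{aligned}
(AB)^{uv}&=\bigsqcup_{z<K}A^{uz}B^{zv}, &\qquad (A^{-1})^{uv}&=(A^{vu})^{-1},\\
(A\sqcup B)^{uv}&=A^{uv}\sqcup B^{uv}, & (\neg A)^{uu}&=\prod_{z<K}\neg(A^{uz}),
\end{aligned}\tag{1}
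$$
and $(\neg A)^{uv}=0$ for $u\ne v$. In the first union, the domains are disjoint because $A$ is a function, and the ranges are disjoint because $B$ is injective. Use balanced binary trees for the $K$-fold operations. This gives a legal term for $E^{uv}$ on $[m]$, of depth $d'\le d(\lceil\log K\rceil+1)$.

Next put $[\alpha,\beta]=\alpha^{-1}\beta^{-1}\alpha\beta$. For five distinct points, direct calculation gives
$$[(a\ b\ c),(c\ d\ e)]=(a\ c\ d).\tag{2}$$
Suppose $\alpha$ is a product of disjoint 3-cycles, each with one point in each of three fixed sheets. Suppose the same holds for $\beta$, and that the two triples share exactly one sheet. Then each cycle of $\alpha$ meets at most one cycle of $\beta$, and conversely. In $[\alpha,\beta]$, unmatched cycles cancel, and each matched pair contributes the cycle given by (2).

For partial injections of $[m]$ we therefore have
$$
\begin{aligned}
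(AB)_{142}&=\big[[A_{123},B_{345}],\,1_{425}\big], &\qquad (A^{-1})_{214}&=[A_{123},1_{145}],\\
(A\sqcup B)_{123}&=A_{123}B_{123}, & (\neg A)_{123}&=1_{123}\,(AA^{-1})_{132}.
\end{aligned}\tag{3}
$$
In the first identity, the inner commutator has one cycle $(x_1\ y_3\ z_4)$ for each chain $xA=y$, $yB=z$. The outer commutator turns it into $(x_1\ z_4\ z_2)$. For the second identity, apply (2) to $(y_2\ y_3\ x_1)$ and $(x_1\ x_4\ x_5)$. The third holds because the supports are disjoint. The fourth holds because $AA^{-1}=1_{\operatorname{dom}A}$.

These identities remain true after any renaming of the sheets. Each right side has at most ten letters; pad it to sixteen with the identity permutation $0_{123}$. Start from $(E^{uv})_{123}$ and rewrite all letters simultaneously by (3). A letter whose term is atomic is rewritten as itself, with padding. After any number $D\ge3d'$ of rounds, there are exactly $16^D$ letters, all atomic. Take $D=3d'$. ∎

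## 3. A shallow term for composing arbitrary maps

### 3.1 Contracting paths

The components of a partial injection $G$ are directed cycles and directed paths. An isolated point counts as a path with no edges. By a *$G$-path* we mean an entire path component. Let $G^\natural$ map the first point of each $G$-path to its last point. In particular $0^\natural=1$.

For terms $Z,Y$ and $b\ge1$, define $\operatorname{Run}_b(Z,Y)=Z_0$, where
$$Y_0=Y,\qquad Y_{i+1}=Y_iY_i,\qquad Z_b=Z,\qquad Z_i=Z_{i+1}Y_i\ \sqcup\ Z_{i+1}(\neg Y_i)\quad(i<b).$$
Its depth exceeds the larger depth of $Z$ and $Y$ by at most $3b$.

**Lemma 5.** Suppose $Z$ and $Y$ are legal, and distinct points of $\operatorname{ran}Z$ lie in distinct components of $Y$. Then $\operatorname{Run}_b(Z,Y)$ is legal and has domain $\operatorname{dom}Z$. It maps $x$ to $xZY^\ell$, where $\ell$ is the largest number below $2^b$ for which this is defined.

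*Proof.* Stage $i$ advances by $2^i$ steps if possible and otherwise stays put. This is binary search for $\ell$. The two parts of each union have disjoint domains. Images of distinct points remain in distinct components of $Y$, so the ranges are disjoint too. ∎

For $b\ge2$ put
$$\Phi_b(G,X)=\operatorname{Run}_b\big((\neg(G^{-1}))X,\ GX\big)\,(\neg G).$$
Its depth exceeds the larger depth of $G$ and $X$ by at most $3b+4\le5b$.

**Lemma 6.** Let $G,X$ be legal, and suppose $H\subseteq G$ and $X\subseteq H^\natural$. Then $\Phi_b(G,X)$ is legal and is contained in $G^\natural$. It contains the endpoint pair of every $G$-path $P$ such that

1. fewer than $2^b$ edges of $P$ lie outside $H$, and
2. $X$ contains the endpoint pair of every $H$-path inside $P$.

*Proof.* The test $\neg(G^{-1})$ selects the first points of the $G$-paths. Both $X$ and $GX$ keep each point in its $G$-component, so Lemma 5 applies. The final test $\neg G$ retains only last points. This proves legality and containment.

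Now let $P$ satisfy conditions 1 and 2. Deleting its edges outside $H$ leaves consecutive $H$-paths $P_0,\dots,P_\ell$, with $\ell<2^b$. The map $X$ sends the first point of $P$ to the last point of $P_0$. The map $GX$ sends the last point of $P_i$ to that of $P_{i+1}$, and is undefined at the last point of $P_\ell$. Apply Lemma 5. ∎

### 3.2 Tours

Let $W=[w]$ and $\Omega=\{0,1,2\}\times\{+,-\}\times W$. Think of the first coordinate as a position and the second as a direction. Put
$$\mathrm{In}=\{(0,+),(2,-)\}\times W,\qquad \mathrm{Out}=\{(0,-),(2,+)\}\times W.$$

Take a map $F:W\to W$ and a linear order on each of its fibres. The associated *tour of $F$* is the bijection $\mathrm{In}\to\mathrm{Out}$ given by
$$
(0,+,x)\mapsto\begin{cases}(0,-,x')&\text{if $x'$ is next after $x$ in its fibre},\\(2,+,xF)&\text{if $x$ is last in its fibre},\end{cases}
$$
$$
(2,-,y)\mapsto\begin{cases}(0,-,x)&\text{if $x$ is first in the fibre over $y$},\\(2,+,y)&\text{if that fibre is empty}.\end{cases}
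$$
Write $\sigma(F)$ for the tour given by the numerical order.

Let $\lambda_0$ be the permutation of $\Omega$ that exchanges positions 1 and 2. Let $\lambda_1$ exchange positions 0 and 1.

**Lemma 7.** If $S_0,S_1$ are tours of $F_0,F_1$, then
$$G=\lambda_0S_0\lambda_0\ \sqcup\ \lambda_1S_1\lambda_1\tag{4}$$
is legal, and $G^\natural$ is a tour of $F_0F_1$.

*Proof.* Omitting the factor $W$, the first part maps $\{(0,+),(1,-)\}$ onto $\{(0,-),(1,+)\}$. The second maps $\{(1,+),(2,-)\}$ onto $\{(1,-),(2,+)\}$. So the union is legal. The $G$-paths start exactly at the points of In and end exactly at the points of Out.

Fix $z\in W$, and let $y_1,\dots,y_p$ be its ordered $F_1$-fibre. Order its $F_0F_1$-fibre by concatenating the $F_0$-fibres over $y_1,\dots,y_p$.

The path from $(2,-,z)$ scans $y_1,y_2,\dots$ until it finds one with a nonempty $F_0$-fibre. It then ends at $(0,-,x)$, where $x$ is first in that fibre. If there is none, it ends at $(2,+,z)$.

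Now suppose $xF_0=y_i$. The path from $(0,+,x)$ ends at the next element of the same $F_0$-fibre, if there is one. Otherwise it resumes the scan after $y_i$. These are exactly the rules for the tour with the concatenated order. ∎

### 3.3 The term

Iterating Lemma 7 over $T$ maps directly gives depth $O(\log w\log T)$, since there may be long paths at every level. We avoid this by weighting the edges. A path of small total weight has few heavy edges, and these can be handled near the root of the term.

Let $\rho$ be the partial injection $(0,-,x)\mapsto(0,+,x)$ of $\Omega$.

**Proposition 8.** For every power of two $T$ and every $s\ge1$, there is a term $R_{T,s}$ of depth $O(\log T+s)$ with the following property. Let $2wT<2^s$, let $f_0,\dots,f_{T-1}:W\to W$ be arbitrary maps, and let $a\in W$. The atoms of $R_{T,s}$ are
$$\sigma(f_t)\ (t<T),\quad 0,\quad 1,\quad\lambda_0,\quad\lambda_1,\quad\rho,\quad 1_{\rm In},\quad 1_{\rm Out},\quad 1_{\{(0,+,a)\}}.$$
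The term is legal, and its value is the single edge $(0,+,a)\mapsto(2,+,af_0\cdots f_{T-1})$.

*Proof.* **Weights.** For each dyadic interval $I\subseteq[T]$ we define a tour $S_I$ of $\prod_{t\in I}f_t$, with a positive integer weight on each edge.

For $I=\{t\}$, take $\sigma(f_t)$ with all weights 1. Otherwise let $I_0,I_1$ be the left and right halves of $I$. Form $G$ from $S_{I_0},S_{I_1}$ by (4), keeping the weights, and put $S_I=G^\natural$. The weight of an edge of $S_I$ is the total weight of the corresponding $G$-path.

Distinct paths are disjoint. By induction, the total weight of $S_I$ is therefore at most $2w|I|$.

**Approximations.** For all integers $q$ we construct legal terms $A_{I,q}$, with $A_{I,q}=0$ for $q\le0$, such that:

- (a) $A_{I,q-1}\subseteq A_{I,q}\subseteq S_I$;
- (b) $A_{I,q}$ contains every edge of $S_I$ of weight less than $2^q$;
- (c) if $|I|=2^j$ and $q\ge0$, then $A_{I,q}$ has depth at most $30(j+q)$.

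For $I=\{t\}$ and $q\ge1$, take the atom $\sigma(f_t)$. For larger $I$, put
$$G_q=\lambda_0A_{I_0,q}\lambda_0\ \sqcup\ \lambda_1A_{I_1,q}\lambda_1 .$$
By induction, the $G_q$ are legal and form an increasing sequence of submaps of $G$. Every edge of $G$ outside $G_q$ has weight at least $2^q$.

Fix $q\ge1$, and set $q_r=q+1-2^r$ for $r\ge0$. Thus $q_0=q$. Define
$$X_r=\begin{cases}1&\text{if }q_r\le0,\\ \Phi_{2^{r+1}}(G_{q_r},X_{r+1})&\text{if }q_r\ge1,\end{cases}$$
and then
$$B=1_{\rm In}\,X_0\,1_{\rm Out},\qquad A_{I,q}=A_{I,q-1}\ \sqcup\ (\neg A_{I,q-1})B .$$

*Claim.* The term $X_r$ is legal, is contained in $G_{q_r}^\natural$, and contains the endpoint pair of every $G_{q_r}$-path of weight less than $2^q$.

We use downward induction on $r$. If $q_r\le0$, then $G_{q_r}=0$ and the claim is clear. Otherwise apply Lemma 6 with $H=G_{q_{r+1}}$. Consider a path of weight less than $2^q$. Each of its edges outside $H$ weighs at least $2^{q_{r+1}}$, so their number is less than
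$$2^{q-q_{r+1}}<2^{2^{r+1}}.$$
Its $H$-paths also weigh less than $2^q$, so $X_{r+1}$ contains their endpoint pairs. This proves the claim.

A $G_q$-path from In to Out is an entire $G$-path, so $B\subseteq S_I$. Conversely, a $G$-path of weight less than $2^q$ has all its edges in $G_q$, so its endpoint pair is in $B$. The two parts of $A_{I,q}$ are submaps of the injection $S_I$ with disjoint domains, so their union is legal. This proves (a) and (b).

For (c), use induction on $j$ and then on $q$. If $q_r\ge1$, the depth of $G_{q_r}$ is at most $30(j-1+q_r)+3$. The applications of $\Phi$ that form $X_r,\dots,X_0$ add at most
$$5(2+4+\dots+2^{r+1})\le20\cdot2^r=20(q-q_r+1).$$
Hence
$$\operatorname{depth}X_0\le\max_{r:\,q_r\ge1}\big(30(j-1+q_r)+3+20(q-q_r+1)\big)\le30(j+q)-7 .$$
Finally,
$$\operatorname{depth}A_{I,q}\le\max(\operatorname{depth}A_{I,q-1}+3,\ \operatorname{depth}X_0+4)\le30(j+q).$$

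**Reading off the result.** Since $2wT<2^s$, the term $S=A_{[T],s}$ has value $S_{[T]}$. This is a tour of $F=f_0\cdots f_{T-1}$. The map $S\rho$ moves $(0,+,x)$ to $(0,+,x')$, where $x'$ is next in the same fibre. It is undefined when $x$ is last, and in that case $S$ leads to $(2,+,xF)$. By Lemma 5 we may take
$$R_{T,s}=\operatorname{Run}_s\big(1_{\{(0,+,a)\}},\ S\rho\big)\,S .\qquad∎$$

### 3.4 Proof of Theorem 2

Pad the program so that $T$ is a power of two. Let $w=km$, let $f_t$ be the map applied by instruction $t$, and let $a$ be the start state. Take $R=R_{T,s}$ with $s$ least such that $2wT<2^s$.

Let $U$ be the set of points $(2,+,y)$ with $y$ accepting. The term $E=R\,1_U\,R^{-1}$ has depth $O(\log(kmT))$. Its value is $1_{\{(0,+,a)\}}$ if the input is accepted, and $0$ otherwise.

Identify $\Omega$ with $[6k]\times[m]$, and let $(0,+,a)$ correspond to $(u,x)$. Lemma 4 gives a word of length $(kmT)^{O(\log k)}$ for $(E^{uu})_{123}$. Each letter is a permutation of $5m$ points that depends on at most one $f_t$, and hence on at most one input variable.

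The product is $(x_1\ x_2\ x_3)$ on accepted inputs and the identity on rejected inputs. Start at $x_1$ and accept at $x_2$. ∎

## 4. Carrying out the simulation in $\mathcal E^0$

### 4.1 Tame relations

We use two groups of classical facts.

**(G)** ([Grz53]; see [Ros84].) The class $\mathcal E^0_*$ contains the graphs of addition and multiplication. It is closed under Boolean operations, bounded quantifiers, and substitution of $\mathcal E^0$ functions. If $P\in\mathcal E^0_*$, then "the least $y<x$ with $P(y,\bar z)$, or 0 if there is none" is an $\mathcal E^0$ function of $x,\bar z$. Every $\mathcal E^0$ function is bounded by some $x_i+c$, and every $\mathcal E^1$ function by some $c(1+\max\bar x)$.

Call a relation or function *easy* if a deterministic Turing machine computes it simultaneously in polynomial time and $O(\sqrt n)$ work space. Here the input is binary, read-only and of length $n$, and the output tape is write-only.

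**(N)** ([Nep70] with [Ben62]; see [HP93, Chapter V].) Every easy relation is rudimentary. That is, it is definable from the graphs of addition and multiplication by Boolean operations and bounded quantifiers. Hence it lies in $\mathcal E^0_*$.

Numbers of size $N^d$ must be handled as tuples of digits. Call a relation $P(N,z_1,\dots,z_r)$ *tame* if, for every fixed $d$, the following relation of $N$ and the digits $a_{ij}$ is in $\mathcal E^0_*$:
$$N\ge2\ \wedge\ \bigwedge_{i,j}a_{ij}<N\ \wedge\ P\Big(N,\ \sum_{j<d}a_{1j}N^j,\ \dots,\ \sum_{j<d}a_{rj}N^j\Big).$$
The variable $N$ is distinguished throughout. A family of maps is tame if its graph is tame, with all indices and parameters counted as variables. Parameters outside a stated range are replaced by 0.

We record three consequences of the definition.

- Easy relations are tame. This follows from (N), since the bits of $\sum_{j<d}a_jN^j$ are computable in logarithmic space.
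- Tame relations are closed under Boolean operations, and under quantifiers bounded by a fixed power of $N$: quantify over the digits. Consequently we may substitute easy functions whose values are bounded by such a power.
- Changing a relation for finitely many $N$ preserves tameness, because for each $d$ this changes finitely many tuples. So we may always assume that $N$ is large.

**Lemma 9.** If $(g_t)_{t\ge0}$ is a tame family of maps $[N]\to[N]$ and $c$ is fixed, then $g_0g_1\cdots g_{N^c-1}$ is tame.

*Proof.* It suffices to show that $g'_t=g_{tN}\cdots g_{tN+N-1}$ is a tame family. We then apply this $c$ times and set $t=0$.

Fix $d$, and let $\bar a$ list the digits of $t$ and of the parameters. For $i<N$, the digits of $tN+i$ are $i$ and those of $t$. Bounded search thus gives $H\in\mathcal E^0$ with $H\le N$ everywhere and
$$H(x,i,N,\bar a)=xg_{tN+i}\qquad\text{whenever }N\ge2\text{ and }x,i,\bar a<N.$$
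Define
$$J(0,x,N,\bar a)=\min(x,N),\qquad J(i+1,x,N,\bar a)=H(J(i,x,N,\bar a),i,N,\bar a).$$
The minimum is in $\mathcal E^0$ by bounded search, and this recursion is bounded by $N$. So $J\in\mathcal E^0$. On valid arguments, $J(N,x,N,\bar a)=xg'_t$. ∎

### 4.2 Evaluating terms

Consider a family of terms $E_N$ whose atoms carry names of $O(\log N)$ bits. Different names may denote the same map. Call the family *navigable* if a Turing machine with input $N$ and $O(\sqrt{\log N})$ work space can follow any branch from the root, in the following sense:

- At each node, it reports the operation there, or that the node is a leaf.
- When told which child to enter, it does so in time polynomial in $\log N$.
- During the descent, it writes on a write-only tape the name of the atom that it eventually reaches.

From now on let $m=\lfloor N/5\rfloor$, so that $5m\le N\le10m$ for $N\ge5$. Identify $(u,x)\in[K]\times[m]$ with the number $um+x$.

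**Lemma 10.** Let $K=K(N)\ge2$ be easy, with $\log K=O(\sqrt{\log N})$. Let $E_N$ be navigable and of depth $O(\log N/\log K)$. Interpret the atom names by a tame family of partial injections of $[K]\times[m]$, possibly with parameters, so that $E_N$ is always legal. Then the value of $E_N$ is tame.

*Proof.* Perform the rewriting of Lemma 4 for $D=C\lceil\log N\rceil$ rounds, where $C$ is a large enough constant. This gives
$$(E_N^{uv})_{123}=\pi_0\pi_1\cdots\pi_{16^D-1},\qquad 16^D=N^{O(1)}.$$

A description of the letter $\pi_p$ is an easy function of $N,u,v,p$. To compute it, read the $D$ base-16 digits of $p$, most significant first. Each digit selects one letter in one round of rewriting. It suffices to store:

- the state of the machine navigating $E_N$;
- a bounded number of integers at most $K$, giving the block indices and the position in the current instance of (1);
- the three sheets and the stage within the rules (3);
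- a round counter.

This takes $O(\sqrt{\log N})$ bits and polynomial time. The atom name goes directly to the output, followed by the block indices and sheets. If the branch ends in a constant $0$ or $1$ introduced by the rewriting, a final flag says so, and the incomplete name is ignored.

The description has $O(\log N)$ bits, so we may quantify over it. For a block or constant $A$, the permutation $A_{ijl}$ acts by $x_i\mapsto y_j\mapsto y_l\mapsto x_i$ for $(x,y)\in A$, and fixes all other points. This is a definition by bounded quantifiers from the graph of $A$. Hence $(\pi_p)$ is a tame family.

Place the five sheets consecutively in $[N]$, and let each $\pi_p$ fix the remaining points. Put $\pi_p=1$ for $p\ge16^D$. By Lemma 9 the product is tame. It sends $x_1$ to $y_2$ exactly when $E_N$ sends $(u,x)$ to $(v,y)$. ∎

**Proposition 11.** Fix $k$, and let $T=4^{\lceil\log N\rceil}$. If $(f_t)$ is a tame family of maps $[km]\to[km]$, then $f_0\cdots f_{T-1}$ is tame.

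*Proof.* Put $w=km$, $K=6k$ and $s=5\lceil\log N\rceil$. For large $N$ we have $2wT<2^s$. The term $R_{T,s}$ has depth $O(\log N)$.

Its atoms are tame, with $a$ as an additional parameter. Indeed, "first", "next" and "last" in a fibre of $f_t$ are expressed by bounded quantifiers over $[w]$. The atoms other than $\sigma(f_t)$ are easy.

It remains to check navigability. Each subterm is specified by a dyadic interval $I$ and a bounded number of integers of size $O(\log N)$. These integers are the level $j$ of $I$, the indices $q$ and $r$, the index $i$ inside $\operatorname{Run}$, and a position in one of the displayed defining formulas.

The integers alone determine the operation at a node and the corresponding integers for its children. So the machine need not store $I$. Whenever the branch passes from $I$ to $I_0$ or $I_1$, it outputs 0 or 1. At a leaf it outputs the kind of atom. If the atom is $\sigma(f_t)$, the bits already written are the binary digits of $t$. This uses $O(\log\log N)$ space.

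Now apply Lemma 10 and Proposition 8. ∎

### 4.3 Proof of Theorem 1

We show by induction on the definition of $f\in\mathcal E^1$ that, for every constant $c\ge1$, the relation
$$\Gamma_{f,c}(N,\bar x,y):\iff \bar x<cN\ \wedge\ f(\bar x)=y$$
is tame. Here $\bar x<cN$ is meant coordinatewise.

*Initial functions.* For zero, successor, projections and addition, the relation is easy.

*Composition.* Let $f(\bar x)=g(g_1(\bar x),\dots,g_r(\bar x))$. By (G), there is $c'$ such that all $g_i(\bar x)<c'N$ whenever $\bar x<cN$. Then $\Gamma_{f,c}$ is equivalent to
$$\exists\bar y<c'N\ \Big(\bigwedge_i\Gamma_{g_i,c}(N,\bar x,y_i)\ \wedge\ \Gamma_{g,c'}(N,\bar y,y)\Big).$$

*Bounded recursion.* Let $f$ be defined from $g$ and $h$. By (G), choose $c'\ge c$ such that $f(t,\bar z)<c'N$ whenever $t,\bar z<cN$. Put $k=10c'$, so that $c'N\le km\le2c'N$. For parameters $n,\bar z<cN$, define maps of $[km]$ by
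$$xf_t=\begin{cases}h(x,t,\bar z)&\text{if }t<n\text{ and }h(x,t,\bar z)<km,\\ x&\text{otherwise}.\end{cases}$$
This family is tame because $\Gamma_{h,2c'}$ is. For large $N$ we have $T\ge cN$, and then
$$f(n,\bar z)=a\,f_0\cdots f_{T-1},\qquad\text{where }a=g(\bar z).$$
Proposition 11 and the tameness of $\Gamma_{g,c}$ complete the induction.

Now let $P\in\mathcal E^1_*$ have characteristic function $\chi$. Apply the tameness of $\Gamma_{\chi,1}$ with one digit per variable. It shows that
$$P'(N,\bar x):\iff N\ge2\ \wedge\ \bar x<N\ \wedge\ P(\bar x)$$
is in $\mathcal E^0_*$. Since $P(\bar x)\iff\bigvee_iP'(x_i+2,\bar x)$, we get $P\in\mathcal E^0_*$.

Finally, the graph of any $f\in\mathcal E^1$ lies in $\mathcal E^1_*=\mathcal E^0_*$. If $f(\bar x)\le x_i+c$, bounded search therefore gives $f\in\mathcal E^0$. The converse is part of (G). ∎

## 5. Proof of Theorem 3

Here the transition map does not depend on time, which lets us save more than a constant factor.

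Treat the inputs $\bar x<N$ as parameters. Code the machine's configurations by binary strings of a fixed length $\log N+O(\sqrt{\log N})$, and so by a set $[w]$. The step map $f:[w]\to[w]$ has an easy graph. Send all accepting configurations to one reserved code $b$, and fix rejecting configurations and invalid codes. Let $a$ be the initial configuration.

As at the end of Section 4.3, it suffices to show that "the $f$-orbit of $a$ contains $b$" is tame.

**Making the map injective.** Call $x\ne b$ a child of $xf$, and order siblings numerically. Define a tame partial injection $\tau$ of $\{+,-\}\times[w]\cong[2w]$ as follows.

- Send $(-,y)$ to $(-,x)$ if $x$ is the first child of $y$, and to $(+,y)$ if $y$ has no child.
- For $x\ne b$, send $(+,x)$ to $(-,x')$ if $x'$ is its next sibling, and to $(+,xf)$ if there is none.

This map preserves the components of the child graph. The component of $b$ is a tree, consisting of the points whose orbit contains $b$. On that tree, $\tau$ is the depth-first traversal from $(-,b)$ to $(+,b)$. Hence the machine accepts exactly when the $\tau$-orbit of $v_0=(+,a)$ reaches $v_*=(+,b)$. Note that $\tau$ is undefined at $v_*$.

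**Short jumps.** Choose an easy integer $e=\Theta(\sqrt{\log N})$ such that $e^2\ge\log N$ and $Q=2^e$ satisfies $2w\le NQ$. Put $M=Q^4$ and $K=10Q$. Since $Km\ge2w$, we can regard $\tau$ as a partial injection of $[K]\times[m]$.

For a parameter $\ell\le M$, the power $\tau^\ell$ is a balanced product of $M$ atoms: atom $i$ is $\tau$ if $i<\ell$, and $1$ otherwise. This term is navigable and has depth $4e=O(\log N/\log K)$. By Lemma 10, the family $(\tau^\ell)_{\ell\le M}$ is tame.

**Landmarks.** A *seed* consists of $6e$ triples $(p,\alpha,\beta)$ with $Q^{10}\le p<2Q^{10}$ and $\alpha,\beta<p$. It has $O(e^2)=O(\log N)$ bits. Its set of landmarks $L$ consists of $v_0$, $v_*$, and all $v<2w$ such that
$$v\equiv\alpha+j\beta\pmod p$$
for one of its triples and some $j<Q^7$. Membership in $L$ is easy. For large $N$, every seed satisfies
$$|L|\le2+6e\,Q^7\,(N/Q^9+1)<N .$$

Suppose the orbit of $v_0$ reaches $v_*$, so that its points are distinct. We claim that some seed puts a landmark among every $M$ consecutive points of the orbit. We use two-point sampling [CG89].

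Fix a set $P$ of $M$ such points. Choose $p$ uniformly among the $\Omega(Q^{10}/e)$ primes in the allowed interval, and choose $\alpha,\beta$ uniformly modulo $p$. At most $M^2\log(2w)=O(Q^8e^2)$ primes divide a nonzero difference of points of $P$. So with probability at least $1-1/Q$, the points of $P$ are distinct modulo $p$.

For such a prime, the $Q^7$ residues $\alpha+j\beta$ are pairwise independent. Each lies in $P\bmod p$ with probability at least $1/(2Q^6)$. By Chebyshev's inequality, they all miss with probability at most $2/Q$.

Thus $6e$ independent triples all miss $P$ with probability at most
$$(3/Q)^{6e}\le2^{-3e^2}\le N^{-3}.$$
There are at most $2w\le N^2$ sets $P$ to consider, so a union bound proves the claim.

**Following the landmarks.** Fix any seed. For $v\in L$, let $vJ$ be the first landmark among those of $v\tau,\dots,v\tau^M$ that are defined. If there is none, put $vJ=v$. The map $J$ is tame, with the seed as a parameter.

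The rank map $v\mapsto|L\cap[v]|$ is tame by Lemma 9. To see this, use a counter modulo $N$ that increases at time $t$ exactly when $t<v$ and $t\in L$. Transport $J$ to $[N]$ by this rank map, fixing the unused ranks. Lemma 9 then shows that $J^N$ is tame.

If $v_0J^N=v_*$ for some seed, then the $\tau$-orbit of $v_0$ reaches $v_*$. Conversely, suppose the orbit reaches $v_*$, and take the seed from the claim. Then $J$ advances from each landmark on the orbit to the next, arrives at $v_*$ in fewer than $N$ steps, and stays there.

Acceptance is therefore equivalent to the existence of a seed with $v_0J^N=v_*$. Seeds are bounded by a fixed power of $N$, so this relation is tame. ∎

## 6. The remaining inclusion

Grzegorczyk's problem now reduces to the single question whether $\mathcal E^0_*$ is all of linear space. To prove equality by the induction of Section 4.3, one would need to divide the width by a power of $N$. For such $k$, the length in Theorem 2 is superpolynomial, so this question remains open.
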